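\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\p{\partial}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global existence near vacuum on the torus]{The Boltzmann equation without angular cutoff on the torus: Global existence near vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vacuum is stable for the non-cutoff Boltzmann equation on $\T^3$, for $0<s<1$ and $0<\gamma+2s\le2$. Every non-negative, smooth, rapidly decaying datum that is small in one weighted Sobolev space generates a global smooth solution, which converges to a Maxwellian. No lower bound on the density and no closeness to an equilibrium or to a homogeneous state are assumed. This follows from a global existence theorem at large Knudsen number for data as large as a power of the Knudsen number.
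\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Cauchy problem
\begin{equation}\label{eq}
f_t+v\cdot\nabla_xf=\nu\,Q(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
where $x\in\T^3=\R^3/\Z^3$, $v\in\R^3$, and $1/\nu$ is the Knudsen number. The collision operator is
\[
Q(g,h)=\int_{\R^3}\int_{\mathbb S^2}B\,\{g'_*h'-g_*h\}\,d\sigma dv_*,\qquad
v',\,v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma,
\]
with the usual notation $h'=h(v')$, $g_*=g(v_*)$, $g_*'=g(v_*')$. Let $\theta$ be the angle between $v-v_*$ and $\sigma$. The cross-section is supported in $\theta\le\pi/2$, where it satisfies
\begin{equation}\label{B}
B=|v-v_*|^\gamma b(\cos\theta),\quad b(\cos\theta)\approx\theta^{-2-2s},\quad 0<s<1,\quad 0<\gamma+2s\le2 .
\end{equation}
This covers the inverse power potentials $r^{-1/s}$, $s<1/2$, for which $\gamma=1-4s$.

On the torus, global smooth solutions are known near a Maxwellian \cite{GS,DLSS,AMSY,CHJ}, also uniformly as $\nu\to0$ \cite{BCD}, and near a given global smooth solution with density bounded below \cite{HJ}. With cutoff, weakly inhomogeneous data go back to \cite{AEP}. For general data, global regularity is only known conditionally \cite{HJ,IS}.

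The stability of the vacuum has been proved in the whole space: by Illner and Shinbrot \cite{IlS} with cutoff, by Luk \cite{Luk} for the Landau equation (see \cite{Li} for very soft potentials), and by Chaturvedi \cite{Ch} for the non-cutoff equation with $0<\gamma+2s<2$. These works rely on the dispersive decay of the density. On the torus the density does not decay, and collisions eventually change the solution completely, however small it is. Nor does the theory near Maxwellians apply, because a small datum divided by its mass is an arbitrary profile. To our knowledge, global existence of smooth solutions for small data was open in this setting.

Let $W_\ell=\la v\ra^\ell=(1+|v|^2)^{\ell/2}$, and set
\[
|h|_{r,\ell}=\|W_\ell h\|_{H^r(\R^3_v)},\qquad
\|h\|_{H^r_\ell}=\|W_\ell h\|_{H^r(\T^3\times\R^3)},\qquad \cS=\bigcap_{r\ge0}H^r_r .
\]
We write $\bar f=\int_{\T^3}f\,dx$, and $\mu_{f_0}$ for the global Maxwellian with the total mass, momentum and energy of $f_0$. Our results are the following.

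\begin{theo}\label{th1}
Assume \eqref{B} and let $\nu=1$. There exist $N$ and $\varepsilon_0,C>0$ such that, if $0\le f_0\in\cS$ and $\|f_0\|_{H^N_N}\le\varepsilon_0$, then \eqref{eq} has a unique non-negative solution $f\in C^\infty([0,\infty);\cS)$. It satisfies $\sup_{t,x}|f|_{0,4}\le C\|f_0\|_{H^N_N}^{1/2}$, and
\begin{equation}\label{conv}
\|f(t)-\mu_{f_0}\|_{H^r_r}=O(t^{-r})\quad\text{as }t\to\infty,\ \text{for every }r\ge0 .
\end{equation}
\end{theo}

\begin{theo}\label{th2}
Assume \eqref{B}. There exist $N_0$ and $\delta_0,\nu_0\in(0,1)$ such that, if
\[
0<\nu\le\nu_0,\qquad 0\le f_0\in\cS,\qquad\iint f_0\,dxdv=1,\qquad \|f_0\|_{H^{N_0}_{N_0}}\le\nu^{-\delta_0},
\]
then \eqref{eq} has a unique non-negative solution $f\in C^\infty([0,\infty);\cS)$. It satisfies \eqref{conv}, $\sup_{t,x}|f|_{0,4}\le\nu^{-1/2}$, and
\[
\sup_x|f-\bar f|_{0,4}\le\nu^{\delta_0}\qquad\text{for }t\ge2\nu^{-(1+s/40)/(1+2s)}.
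\]
\end{theo}

\begin{rema}
The data may vanish on open sets of $x$. Theorem \ref{th2} applies to any fixed non-negative datum in $\cS$ of mass one when $\nu$ is small. Theorem \ref{th1} needs more, namely that the admissible size grows like a power of $1/\nu$. The indices $N,N_0$ are not optimized, and the very soft range $\gamma+2s\le0$ is not treated.
\end{rema}

We use an energy method, as do Alexandre, Morimoto, Ukai, Xu and Yang \cite{AMUXY1,AMUXY2}. They measure the dissipation by a non-isotropic norm built from the cross-section and a Maxwellian, and absorb the nonlinear term because its arguments are small. Here the Maxwellian in that norm is replaced by the solution itself, which is large after normalization. In place of smallness we use the fact that the first argument of $Q$ can be measured partly in $H^{-1}_v$ (Proposition \ref{upper}). Free transport makes the derivatives of $f$ small in this norm, on average in time. The energy estimate then holds slightly beyond the enhanced dissipation time $\nu^{-1/(1+2s)}$ found near Maxwellians in \cite{BCD} (see \cite{CLN} for the Landau operator). After that time the solution is nearly homogeneous, and the conservation laws and the $H$-theorem control it.

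Section 2 contains the estimates on the collision operator. Local existence, allowing vacuum regions, is proved in Section 3, and the two theorems in Section 4.

\section{Functional estimates of the collision operator}

In this section functions are real and depend on $v$ only, and $(\cdot,\cdot)$ is the $L^2$ inner product. Estimates are proved for Schwartz functions and extend by density. Constants depend on $\gamma,s,b$ and on the indices of the norms. Note that $|\gamma|<2$ and $\gamma+s>-1$. For $G\ge0$ put
\[
\tn h_G^2=\iiint B\,G_*(h'-h)^2\,d\sigma dv_*dv,\qquad
\cN_G(h)=\iint|v-v_*|^\gamma G_*h^2\,dv_*dv .
\]
For a Maxwellian $G$, the first quantity is the leading part of the norm of \cite{AMUXY1}.

We recall a Carleman type representation, cf.\ \cite{Al,ADVW,Si}. For $u\ne0$ write $\sigma=\cos\theta\,u/|u|+\sin\theta\,\omega$ with $\omega\perp u$. Let $\pi_u$ be the image of the measure $b\cos^{-3-\gamma}(\theta/2)\,d\sigma$ under $\sigma\mapsto z=|u|\tan(\theta/2)\,\omega$. It is even, and the law of $|z|$ is comparable to $|u|^{2s}r^{-1-2s}dr$ on $(0,|u|]$. Since $v-v'\perp v'-v_*$ and $|v'-v_*|=|v-v_*|\cos(\theta/2)$,
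\begin{equation}\label{cv}
\iiint B\,F(v_*,v,v')\,d\sigma dv_*dv=\iiint|u|^\gamma F(v-u,v+z,v)\,\pi_u(dz)\,du\,dv .
\end{equation}
Applying this to $(Q(g,h),\phi)=\iiint Bg_*h(\phi'-\phi)$ gives
\begin{equation}\label{rep}
Q(g,h)=\int|u|^\gamma g(v-u)\,\cA_uh\,du+c_b\,(|\cdot|^\gamma*g)\,h,
\end{equation}
where $\cA_uh(v)=\mathrm{p.v.}\int(h(v+z)-h(v))\,\pi_u(dz)$ and $c_b=\int b\,(\cos^{-3-\gamma}(\theta/2)-1)\,d\sigma$. Denote the first term of \eqref{rep} by $Q_1(g,h)$. For the second, we have
\begin{equation}\label{zero}
|\cdot|^\gamma*|g|\lesssim W_2\,|g|_{s,4},\qquad
\big|(|\cdot|^\gamma*|g|)\,h\big|_{0,-2}\lesssim|g|_{0,4}|h|_{s,0}.
\end{equation}
Indeed, $|v-v_*|^\gamma\lesssim\la v\ra^2\la v_*\ra^2$ when $|v-v_*|\ge1$. On the unit ball $|\cdot|^\gamma\in L^{6/(3+2s)}$, and the inequalities of H\"older, Young and Sobolev apply.

Let $Q^*(g,\cdot)$ be the adjoint of $Q(g,\cdot)$, and define
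\[
[g]=|g|_{-1,0}^{\kappa}\,|g|_{0,8}^{1-\kappa}\le|g|_{0,8},\qquad\kappa=\frac s{1+2s}.
\]

\begin{prop}\label{upper}
We have
\begin{align}
|Q(g,h)|_{0,-4}&\lesssim[g]\,|h|_{2s,0}+|g|_{0,4}|h|_{s,0},\label{ua}\\
|Q(g,h)-Q^*(g,h)|_{0,-4}&\lesssim|g|_{0,4}|h|_{s,0},\label{ub}\\
|Q(g,h)|_{-2s,0}&\lesssim|g|_{0,8}|h|_{0,4}.\label{uc}
\end{align}
\end{prop}

\begin{proof}
The Cauchy--Schwarz inequality in $u$ and the bound $\la u\ra\lesssim\la v\ra\la v-u\ra$ give
\begin{equation}\label{cs}
\Big|\int g(v-u)F(u,v)\,du\Big|_{0,-4}\lesssim|g|_{0,4}\,\|\la u\ra^{-4}F\|_{L^2_{u,v}} .
\end{equation}
When $F=m(u,D_v)h$, the last norm is computed by Plancherel's theorem. We shall use that $\la u\ra^{-4}|u|^{\gamma+2s}$ and $\la u\ra^{-4}|u|^{\gamma+s}$ belong to $L^2$.

The operator $\cA_u$ is the Fourier multiplier $-a(u,\xi)$, with
\[
a(u,\xi)=2\int\sin^2(z\cdot\xi/2)\,\pi_u(dz)=\psi(|u\wedge\xi|),\qquad\psi(r)\lesssim r^{2s}.
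\]
By Minkowski's inequality, $|\sqrt{\psi(r)}-\sqrt{\psi(r')}|\le\sqrt{\psi(|r-r'|)}$. Hence $m=|u|^\gamma a$ satisfies, for $|y|\le1$,
\[
|m(u-y,\xi)-m(u,\xi)|\lesssim|\xi|^{2s}\big(|y|^s|u|^{\gamma+s}\mathbf 1_{|u|\ge2|y|}+\mathbf 1_{|u|<2|y|}\big).
\]
Let $g_\eta$ be a compactly supported mollification of $g$ at scale $\eta\le1$. In $Q_1(g-g_\eta,h)$ we move the mollification onto $m$. Then \eqref{cs} yields
\[
|Q_1(g,h)|_{0,-4}\lesssim\big(\eta^s|g|_{0,4}+|g_\eta|_{0,4}\big)|h|_{2s,0}.
\]
Moreover $|g_\eta|_{0,4}^2\le|g_\eta|_{0,0}|g_\eta|_{0,8}\lesssim\eta^{-1}|g|_{-1,0}|g|_{0,8}$. The choice $\eta^{1+2s}=|g|_{-1,0}/|g|_{0,8}$, together with \eqref{zero}, proves \eqref{ua}.

From the weak form, $Q^*(g,h)=-\int|u|^\gamma g(v-u)\,\tilde a(u,D_v)h\,du$, where
\[
\tilde a=\mathrm{p.v.}\int b\,(1-e^{i\tilde z\cdot\xi})\,d\sigma,\qquad\tilde z=\tfrac12(|u|\sigma-u).
\]
Since $|\tilde z-z|\lesssim\theta^2|u|$ and $\cos^{-3-\gamma}(\theta/2)=1+O(\theta^2)$,
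\[
|a-\tilde a|\lesssim\int b\,\min\{1,\theta^2|u||\xi|\}\,d\sigma\lesssim(|u||\xi|)^s .
\]
So \eqref{ub} follows from \eqref{cs} and \eqref{zero}. Finally \eqref{ua} and \eqref{ub} give $|Q^*(g,\phi)|_{0,-4}\lesssim|g|_{0,8}|\phi|_{2s,0}$, which is \eqref{uc} by duality.
\end{proof}

Next we commute with the weight. The remainder below will be absorbed by taking the weight large, as in \cite{HJ,AMSY}.

\begin{prop}\label{comm}
Let $k\ge8$ and $l\in\{k,k+4\}$. Then
\[
\big|\big(W_kQ(g,h)-W_{k-l}Q(g,W_lh),\phi\big)\big|\le C|g|_{0,4}|h|_{s,k+4}|\phi|_{0,0}+\cR,
\]
where, with $C_b$ independent of $k$,
\[
\cR\lesssim|g|_{0,k+2}|h|_{0,2}|\phi|_{0,0}\qquad\text{and}\qquad
\cR\le C_b\,\cN_{|h|}(W_kg)^{1/2}\cN_{|h|}(\phi)^{1/2}.
\]
\end{prop}

\begin{proof}
By \eqref{rep}, the commutator equals $\iint|u|^\gamma g(v-u)h(v+z)\,\Omega\,\pi_u(dz)du$, with $\Omega=W_{k-l}(v)(W_l(v)-W_l(v+z))$.

For $|z|\le1$ we have $\Omega=z\cdot V(v)+O(|z|^2W_k)$ with $|V|\lesssim W_k$. As $\pi_u$ is even, $h(v+z)$ may be replaced by $h(v+z)-h(v)$ in the linear term. The norm $|\cdot|_{0,4}$ of the $z$-integral is thus at most
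\[
C|h|_{s,k+4}\int_{|z|\le1}|z|^{1+s}\pi_u(dz)\lesssim|u|^{2s}|h|_{s,k+4}.
\]
The same bound holds for the region $|z|>1$, $\la v\ra\le10\la v+z\ra$, where $W_4(v)|\Omega|\lesssim W_{k+4}(v+z)$. Both parts are then estimated by \eqref{cs}.

In the remaining region $|\Omega|\le W_k(v)$. In the original variables of \eqref{cv} this region is $|v'-v|>1$, $\la v'\ra>10\la v\ra$. There $|v'-v|=\sin(\theta/2)|v-v_*|$ implies
\[
\la v'\ra\le\tau\la v_*\ra,\qquad\tau=\tfrac54\sin(\theta/2)<1 .
\]
So the contribution $\cR$ of this region satisfies
\[
\cR\le\iiint B\tau^8|W_kg|_*|h||\phi'|
\le\Big(\iiint B\tau^4|h|(W_kg)_*^2\Big)^{1/2}\Big(\iiint B\tau^{12}|h|\phi'^2\Big)^{1/2}.
\]
In the last integral, the change of variables $v_*\mapsto v'$ produces the factor $\sin^{-3-\gamma}(\theta/2)$, and $\int b\,\theta^{9-\gamma}d\sigma<\infty$. This gives the second bound on $\cR$. For the first, use $|v-v_*|^\gamma\lesssim\la v_*\ra^2$ in this region and repeat the argument with $\gamma=0$.
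\end{proof}

Taking $l=k+4$ and using \eqref{ua}, we obtain
\begin{equation}\label{wu}
|(W_kQ(g,h),\phi)|\le C\big([g]\,|h|_{2s,k+4}+|g|_{0,4}|h|_{s,k+4}\big)|\phi|_{0,0}+\cR .
\end{equation}
In particular, for every $k\ge8$,
\begin{equation}\label{tame}
|Q(g,h)|_{0,k}\lesssim|g|_{0,8}|h|_{2s,k+4}+|g|_{0,k+2}|h|_{0,2}.
\end{equation}

\begin{prop}\label{sym}
For $G\ge0$,
\begin{equation}\label{id}
2(Q(G,h),h)+\tn h^2_G=c_b\,\cN_G(h).
\end{equation}
Moreover, there is an integer $k\ge8$ such that for all $G\ge0$ and $h$,
\begin{multline}\label{top}
2\big(Q(G,h)+Q(h,G),W_{2k}h\big)+\tn h_G^2\\
\lesssim\big(|G|_{s,2k+4}|h|_{0,k}+[h]\,|G|_{2s,k+4}\big)|h|_{0,k}.
\end{multline}
\end{prop}

\begin{proof}
By \eqref{rep},
\[
2hQ(G,h)=Q(G,h^2)+c_b(|\cdot|^\gamma*G)h^2-\iint|u|^\gamma G(v-u)\big(h(v+z)-h(v)\big)^2\pi_u(dz)du .
\]
Integration and \eqref{cv} give \eqref{id}. With $\varphi$ the azimuthal angle of $\sigma$,
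\begin{equation}\label{en}
\la v'\ra^2=\la v\ra^2\cos^2\tfrac\theta2+\la v_*\ra^2\sin^2\tfrac\theta2+\sin\theta\,|v\wedge v_*|\cos\varphi .
\end{equation}
Expand the $k$-th power. Odd powers of $\cos\varphi$ integrate to zero, so
\[
\int b\,(W_{2k}'-W_{2k})\,d\sigma\le-c_kW_{2k}+C\la v\ra^{2k-2}\la v_*\ra^{2k},\qquad c_k=\int b\,(1-\cos^{2k}\tfrac\theta2)\,d\sigma .
\]
Using $W_{2k}\ge1$ and \eqref{zero}, we get
\[
2(Q(G,h),W_{2k}h)+\tn h_G^2+(c_k-c_b)\,\cN_G(W_kh)\lesssim|G|_{s,2k+4}|h|_{0,k}^2 .
\]
Since $b$ is not integrable, $c_k\to\infty$. Choose $k$ with $c_k\ge c_b+2C_b$ and add twice \eqref{wu} for $Q(h,G)$, whose remainder is at most $C_b\cN_G(W_kh)$.
\end{proof}

This $k$ is fixed from now on. For $A\ge2$, we call $G\ge0$ \emph{$A$-admissible} if
\[
\int GW_2\,dv\le A\qquad\text{and}\qquad\int_{\{|v|\le A\}\setminus S}G\,dv\ge\tfrac12\quad\text{whenever }|S|\le1/A .
\]
The next lower bound is that of \cite{ADVW}, with the dependence on $A$ made explicit.

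\begin{prop}\label{coer}
If $G$ is $A$-admissible, then $|h|_{s,-1}^2\lesssim A^C\big(\tn h_G^2+|h|_{0,1}^2\big)$.
\end{prop}

\begin{proof}
Let a ball of radius $r$ have volume $1/(2A)$. Take a smooth partition of unity $(\zeta_i)$ with at most $A^C$ terms and $|\nabla\zeta_i|\le A^C$, such that $\zeta_0$ is supported in $|v|\ge A+1$ and every other $\zeta_i$ in a ball of radius $r/2$. Let $G_i$ be the restriction of $G$ to the points of $\{|v_*|\le A\}$ at distance at least $r/2$ from $\operatorname{supp}\zeta_i$. Then $G_i$ has mass at least $1/2$ outside any set of measure $1/(2A)$.

On the supports of $G_i(v_*)$ and $\zeta_i(v)$ we have $|v-v_*|^\gamma\ge A^{-C}W_{-2}(v)$. For $F_i=\zeta_iW_{-1}h$,
\[
|F_i'-F_i|\le\zeta_iW_{-1}|h'-h|+A^C|h'||v'-v| .
\]
Therefore, by \eqref{cv} with $\gamma=0$,
\[
\iiint b\,G_{i*}(F_i'-F_i)^2\lesssim A^C\big(\tn h_G^2+|h|_{0,1}^2\big).
\]
By \cite[Section 5]{ADVW}, the left side is at least a constant times
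\[
\int|\hat F_i(\xi)|^2\int b\big(\tfrac{\xi}{|\xi|}\cdot\sigma\big)\big(\hat G_i(0)-|\hat G_i(\xi^-)|\big)d\sigma d\xi,\qquad\xi^-=\tfrac12(\xi-|\xi|\sigma).
\]
Now $\hat G_i(0)-|\hat G_i(\eta)|=\int G_i(1-\cos(v\cdot\eta+\vartheta))dv$ for some phase $\vartheta$. If $|\eta|\ge1$, the set of $|v|\le A$ for which $v\cdot\eta+\vartheta$ is within $cA^{-4}$ of $2\pi\Z$ has measure at most $1/(2A)$, for small $c$. Hence $\hat G_i(0)-|\hat G_i(\eta)|\gtrsim A^{-8}$ for $|\eta|\ge1$. The inner integral is thus $\gtrsim A^{-8}|\xi|^{2s}$ for $|\xi|\ge4$. Summing over $i$ ends the proof.
\end{proof}

Lastly we need a Povzner inequality that is uniform over a family of weights.

\begin{prop}\label{pov}
Let $q\ge4$, $R\ge0$ and $\phi=W_{q+4}(W_2+R)^{-2}$. There are $c,C>0$, independent of $R$, such that for $F\ge0$
\[
(Q(F,F),\phi)\le\int F\phi\,W_\gamma\Big(-c\int F\,dv_*+C\,W_{-2}\int FW_2\,dv_*\Big)dv .
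\]
\end{prop}

\begin{proof}
Write $\phi=\Phi(e)$, with $e=\la v\ra^2$, $e_*=\la v_*\ra^2$. Uniformly in $R$, we have $e^2\Phi''\approx\Phi$ and $\Phi(2e)\lesssim\Phi(e)$, and $\Phi/e^2$ is non-decreasing. Suppose $e_*\le e$ and put $\tau=\sin^2(\theta/2)\le1/2$, $u=v-v_*$. The last term of \eqref{en} has mean zero in $\varphi$ and is bounded by $\theta|u|\sqrt{e_*}$. By Taylor's formula, the $\varphi$-average of $\phi'+\phi_*'-\phi-\phi_*$ is at most
\[
\Psi(\tau)-\Psi(0)+C\theta^2|u|^2e_*e^{-2}\Phi(e),
\]
where $\Psi(\tau)=\Phi(e-\tau(e-e_*))+\Phi(e_*+\tau(e-e_*))$. By convexity $\Psi'\le0$ on $[0,1/2]$. If $e_*\le e/4$, then also $\Psi'\le-c\Phi(e)$ on $[0,1/4]$, and $|u|\approx\sqrt e$. In all cases $|u|^{\gamma+2}\lesssim e^{\gamma/2+1}$. Since $\mathbf 1_{e_*\le e/4}\ge1-4e_*/e$, we obtain
\[
\int B\,(\phi'+\phi_*'-\phi-\phi_*)\,d\sigma\le\Phi(e)e^{\gamma/2}(-c+Ce_*/e),\qquad C\ge c.
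\]
By symmetry, $(Q(F,F),\phi)$ is the integral of $FF_*$ times the left side over $e_*\le e$. The right side is non-negative for $e_*>e$, so its integral may be extended to all $v,v_*$.
\end{proof}

\section{Local existence}

The inner product is now that of $L^2(\T^3\times\R^3)$. Given $\lambda\ge1$, set
\[
\p=(\nabla_x,\lambda^{-1}\nabla_v),\qquad\|h\|_{r,\ell}=\big\|(1-\Delta_x-\lambda^{-2}\Delta_v)^{r/2}W_\ell h\big\|_{L^2}.
\]
The following standard facts hold uniformly in $\lambda$. Derivatives and weights may be reordered, up to equivalent norms. For $r\ge0$,
\[
\big\||h|_{r,\ell}\big\|_{L^2_x}\le\lambda^r\|h\|_{r,\ell},\qquad\big\||h|_{r,\ell}\big\|_{L^\infty_x}\lesssim\lambda^r\|h\|_{r+2,\ell}.
\]
Finally, if $(r,\ell)=(1-\vartheta)(r_0,\ell_0)+\vartheta(r_1,\ell_1)$ with $0\le\vartheta\le1$, then
\begin{equation}\label{int}
\|h\|_{r,\ell}\lesssim\|h\|_{r_0,\ell_0}^{1-\vartheta}\|h\|_{r_1,\ell_1}^\vartheta,\qquad\text{and also}\quad\|h\|_{-4,\ell}\lesssim\lambda^{3/2}\|W_\ell h\|_{L^1}.
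\end{equation}

Fix $\delta=\min\{s/9,(1-s)/2\}$, an integer $d\ge12/(s(1-s))$, and $w=2k+d$. For $0\le f\in\cS$ and $n\ge10$, define
\begin{gather*}
\cE_n=\sum_{|\alpha|=n}\|\p^\alpha f\|_{0,k}^2,\qquad
\cD_n=\sum_{|\alpha|=n}\int\tn{\p^\alpha f}_f^2\,dx,\qquad M_q=\iint fW_q\,dxdv,\\
X_n=\cE_n^{1/2}+\|f\|_{n-\delta,w},\qquad
\Theta_n=\sum_{1\le|\beta|\le n}\big\||\p^\beta f|_{-1,0}\big\|_{L^2_x}.
\end{gather*}
Then $\|f\|_{n,k}\lesssim X_n$. As in \cite{HJ,LLX}, weights are recovered from $L^1$ moments: by \eqref{int},
\begin{equation}\label{rec}
\|f\|_{n-\delta,w}\lesssim\big(\cE_n^{1/2}+\|f\|_{L^2}\big)^{1-\vartheta}\big(\lambda^{3/2}M_{w/\vartheta}\big)^\vartheta,\qquad0<\vartheta\le\frac{\delta}{n+4}.
\end{equation}

\begin{prop}\label{nonlin}
Let $0\le f\in\cS$, $n\ge10$, and
\[
Z_n=\min\big\{\|f\|_{n-2,w},\ \Theta_n^\kappa X_n^{1-\kappa}+\lambda^{-s}X_n\big\}.
\]
Then, uniformly in $\lambda$,
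\[
2\sum_{|\alpha|=n}\big(\p^\alpha Q(f,f),W_{2k}\p^\alpha f\big)+\cD_n\lesssim\lambda^{2s}Z_nX_n^2 .
\]
\end{prop}

\begin{proof}
We drop the index $n$ and put $\{g\}=[g]+\lambda^{-s}|g|_{0,k+2}$. The inequalities of H\"older and Sobolev in $x$ give
\begin{align}
\|\{\p^\beta f\}\|_{L^\infty_x}&\lesssim Z,&&1\le|\beta|\le6,\label{z1}\\
\|\{\p^\beta f\}\|_{L^2_x}\|f\|_{n-2,w}&\lesssim ZX,&&1\le|\beta|<n.\label{z2}
\end{align}
The bound \eqref{z2} also holds for $|\beta|=n$ with $[\,\cdot\,]$ in place of $\{\cdot\}$. By translation invariance, $\p^\alpha Q(f,f)=\sum\binom\alpha\beta Q(\p^\beta f,\p^{\alpha-\beta}f)$.

The terms $\beta=0$ and $\beta=\alpha$, together with $\cD$, are bounded by \eqref{top} with $G=f$, $h=\p^\alpha f$. They contribute at most
\[
C\|f\|_{4,w}\big(\lambda^sX+\lambda^{2s}\|[\p^\alpha f]\|_{L^2_x}\big)X\lesssim\lambda^{2s}ZX^2 .
\]

For $2\le|\beta|<n$ we use \eqref{wu} with the first bound on $\cR$. If $|\beta|\le6$, apply \eqref{z1} and $\|\p^{\alpha-\beta}f\|_{2s,k+4}\lesssim\|f\|_{n-\delta,w}$. If $|\beta|>6$, apply \eqref{z2} and take $\p^{\alpha-\beta}f$ in $L^\infty_x$, which costs $\|\p^{\alpha-\beta}f\|_{4,w}\lesssim\|f\|_{n-2,w}$.

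For $|\beta|=1$ we integrate by parts, following \cite{HST}. Let
\[
h=\p^{\alpha-\beta}f,\qquad H=W_kh,\qquad T=Q(\p^\beta f,\cdot),\qquad T'=Q(\p^{2\beta}f,\cdot)=[\p^\beta,T].
\]
Note that $\|H\|_{1-\delta,4}\lesssim X$ and $s+\delta\le1-\delta$. We claim that for $|r|\le1$,
\begin{equation}\label{op}
\begin{split}
\|T\phi\|_{r,-4}+\|T'\phi\|_{r,-4}&\lesssim\lambda^{2s}Z\|\phi\|_{2s+r,0},\\
\|(T-T^*)\phi\|_{r,-4}&\lesssim\lambda^{2s}Z\|\phi\|_{s+r,0}.
\end{split}
\end{equation}
For $r=0$ this is \eqref{ua}, \eqref{ub} and \eqref{z1}. For $r=1$ use the Leibniz rule, which holds for $Q$ and $Q^*$. For $r=-1$ write $\phi=\phi_0+\sum\p_i\phi_i$, with $\phi_0,\phi_i$ one order smoother than $\phi$, and use the same rule. Interpolation gives the claim.

By Proposition \ref{comm} with $l=k$, replacing $W_kTh$ by $TH$ in $(W_kTh,W_k\p^\beta h)$ costs at most $C\lambda^{2s}ZX^2$. Next,
\[
(TH,W_k\p^\beta h)=\tfrac12\big((T-T^*)H,\p^\beta H\big)-\tfrac12(T'H,H)-\big(TH,(\p^\beta W_k)h\big).
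\]
Apply \eqref{op} with $r=\delta$ to the first term and with $r=-s$ to the other two. Each is at most $C\lambda^{2s}ZX^2$.
\end{proof}

The commutator $[\p^\alpha,v\cdot\nabla_x]$ is $\lambda^{-1}$ times a combination of the $\p^{\alpha'}$ with $|\alpha'|=|\alpha|$. So for a non-negative solution of \eqref{eq} with values in $\cS$, Proposition \ref{nonlin} and Proposition \ref{pov} with $R=0$ give
\begin{align}
\frac d{dt}\cE_n+\nu\cD_n&\lesssim\lambda^{-1}\cE_n+\nu\lambda^{2s}Z_nX_n^2,\label{E}\\
\frac d{dt}M_q&\lesssim\nu X_{10}M_q,\qquad q\ge4.\label{M}
\end{align}

Local existence with polynomial decay is proved in \cite{HST} for soft potentials, and in \cite{HJ,LLX} for hard potentials with density bounded below. Since we allow vacuum regions, we give a proof of the version needed here.

\begin{theo}\label{local}
Let $\nu>0$ and $0\le f_0\in\cS$. Then \eqref{eq} has a unique maximal non-negative solution $f\in C^\infty([0,T^*);\cS)$. If $T^*<\infty$, then $X_{10}$ is unbounded on $[0,T^*)$.
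\end{theo}

\begin{proof}
The norms for different $\lambda$ are equivalent, so let $\lambda=1$. For $0<\eta\le1$ consider
\[
f_t+\eta\cL f=\nu Q(f,f)-v\cdot\nabla_xf,\qquad\cL=-\Delta_{x,v}+W_{2d}.
\]
The operator $\cL$ is positive and self-adjoint, and the domain of $\cL^{r/2}$ is $\cH^r=H^r_0\cap H^0_{dr}$. By \eqref{int}, $\cH^r\subset H^{r'}_\ell$ if $r',\ell\ge0$ and $r'+\ell/d\le r$. Together with \eqref{tame} and the choice of $d$, this shows that the right side is a bounded polynomial map from $\cH^{r+1+s}$ to $\cH^r$ for $r\ge4$. As $1+s<2$, semilinear parabolic theory \cite{He} provides a local solution, smooth with values in $\cS$, which continues as long as it is bounded in $\cH^6$.

This solution is non-negative. To see it, test with $-2W_{2k}f^-$, where $f^\pm=\max\{\pm f,0\}$, and write $Q(f,f)=Q(f^+,f)-Q(f^-,f)$. By convexity, $-2f^-\cA_uf\le\cA_u((f^-)^2)$. So the proof of Proposition \ref{sym} bounds the contribution of $Q(f^+,f)$ by $C\|f^-\|_{0,k}^2$, with $C$ depending on $f$. By \eqref{tame}, that of $Q(f^-,f)$ is at most $C\|f^-\|_{0,k+2}\|f^-\|_{0,k}$, and it is absorbed using the term $\eta\|f^-\|^2_{0,k+d}$ given by $\cL$. Gronwall's lemma yields $f^-=0$.

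The term $\eta\cL f$ adds at most $CM_q$ to \eqref{M}, and at most $CX_n^2$ to \eqref{E}, because $w\ge k+d$. Moreover \eqref{rec} and Young's inequality give $X_n\lesssim\cE_n^{1/2}+M_{q(n)}$ for some $q(n)$. Uniformly in $\eta$ we thus have
\[
\frac d{dt}\cE_n\lesssim(1+\|f\|_{n-2,w})\big(\cE_n+M_{q(n)}^2\big),\qquad\frac d{dt}M_q\lesssim(1+X_{10})M_q .
\]
For $n=10$ these bound $\cE_{10}+M_{q(10)}^2$ on a time interval depending only on its initial value and on $\nu$. On this interval all moments are bounded. Then so is every $\cE_n$, by induction, since $\|f\|_{n-2,w}\le X_{n-1}$. The Arzel\`a--Ascoli theorem gives a solution of \eqref{eq} as $\eta\to0$. If $X_{10}$ stays bounded up to a finite time, so do the moments by \eqref{M}, and the solution continues.

For two solutions $f_1,f_2$, let $G=(f_1+f_2)/2$ and $h=f_1-f_2$. Then $h_t+v\cdot\nabla_xh=\nu(Q(G,h)+Q(h,G))$, and \eqref{top} with Gronwall's lemma gives $h=0$.
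\end{proof}

\section{Global existence}

Let $f$ be the maximal solution, with total mass one and $\nu<1$. We take $n=10$, drop this index, and set
\[
\Lambda=\nu^{-1/(1+2s)},\qquad p=s/40,\qquad\lambda=\Lambda^{1+p}.
\]
Thus $\nu\lambda=\Lambda^{p-2s}$ and $\nu\lambda^{1+2s}\le\Lambda^{3p}$. We work under the a priori assumption
\begin{equation}\label{boot}
X(t)\le\Lambda^\epsilon\qquad\text{for }0\le t<T.
\end{equation}
The letter $P$ stands for quantities of the form $C\Lambda^{C\epsilon}$, with $C$ depending only on $\gamma,s,b$. The number $\epsilon$ is chosen small, and then $\Lambda$ large, so that $P$ is dominated by each of the finitely many fixed powers of $\Lambda$ that occur. With this choice, and constants independent of $\Lambda$, $T$ and $f_0$, we shall prove two estimates.

\begin{prop}[Energy estimate]\label{energy}
Under \eqref{boot}, we have $\cE(t)\lesssim\cE(0)+1$ for $0\le t<T$, and $\cE(t)\lesssim\Lambda^{-p/20}$ for $2\lambda\le t<T$.
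\end{prop}

\begin{prop}[Macroscopic estimate]\label{macro}
There is $q_0\ge4$ with the following property. Under \eqref{boot}, if $q\ge q_0$, $K\ge2$ and $\|f_0\|_{H^0_{q+2}}\le K$, then
\[
M_q(t)+\|f(t)\|_{L^2}\le K^{C_q}\qquad\text{for }0\le t<T,
\]
with $C_q$ independent of $K$.
\end{prop}

\subsection{Energy estimate}
Let $I\subset[0,T)$ be a closed interval with left endpoint $t_0$ and length at most $2\lambda$. Denote by $\hat h(j,\xi)$, $j\in2\pi\Z^3$, the Fourier transform in $(x,v)$, and put $L_j=\Lambda|j|^{1/(1+2s)}$. We begin with an averaging lemma, in the spirit of \cite{Bo}.

\begin{lemm}\label{avg}
Let $h=\p^\beta f$ or $h=W_{-1}\p^\beta f$, with $|\beta|\le10$, and let $0<R_j\le L_j$. Then
\[
\int_I\sum_{j\ne0}\frac{L_j}{R_j}\int_{|\xi|\le R_j}|\hat h|^2\,d\xi\,dt\le P\lambda .
\]
\end{lemm}

\begin{proof}
We have $(\p_t-j\cdot\nabla_\xi)\hat h=\lambda^{-1}\hat S_1+\nu\hat S_2$. Here $\|S_1\|_{L^2}\lesssim X$ and, by \eqref{uc}, $\|S_2\|_{L^2_xH^{-2s}_v}\lesssim X^2$. The multiplier
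\[
m_j(\xi)=\arctan\Big(\frac{j\cdot\xi}{|j|R_j}\Big)\la\xi/L_j\ra^{-2}
\]
satisfies
\[
\frac j{|j|}\cdot\nabla_\xi m_j\ge\frac{\mathbf 1_{|\xi|\le R_j}}{4R_j}-\frac C{L_j},\qquad|m_j|\lesssim\min\{1,L_j^{2s}\la\xi\ra^{-2s}\}.
\]
Multiply the identity
\[
\frac d{dt}\int m_j|\hat h|^2d\xi+\int j\cdot\nabla_\xi m_j\,|\hat h|^2d\xi=2\,\mathrm{Re}\int m_j(\lambda^{-1}\hat S_1+\nu\hat S_2)\,\overline{\hat h}\,d\xi
\]
by $L_j/|j|$, sum over $j\neq0$ and integrate over $I$. Since $L_j/|j|\le\Lambda\le\lambda$ and $\nu L_j^{1+2s}=|j|$, the quantity in the lemma is at most $C\lambda\sup_I(X^2+X^3)$.
\end{proof}

Take $R_j=\Lambda^{1/3}$. The frequencies $|\xi|>R_j$ gain a factor $\Lambda^{-1/3}$ in $H^{-1}_v$. The $x$-average of $\p^\beta f$, $\beta\ne0$, either vanishes or is $\lambda^{-1}$ times a $v$-derivative, so its $H^{-1}_v$ norm is $O(\lambda^{-1}X)$. Hence
\begin{equation}\label{theta}
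\int_I\Theta^2\,dt\le P\lambda\Lambda^{-2/3}.
\end{equation}
By H\"older's inequality and $\kappa/3>s/9>4p$,
\[
\nu\lambda^{2s}\int_IZX^2\,dt\le P\Lambda^{3p}\big(\Lambda^{-\kappa/3}+\Lambda^{-s}\big)\le\Lambda^{-p}.
\]
So \eqref{E} and Gronwall's lemma give
\begin{equation}\label{win}
\sup_I\cE+\nu\int_I\cD\,dt\lesssim\cE(t_0)+\Lambda^{-p}.
\end{equation}
No lower bound on the density has been used so far. The next lemma uses the dissipation.

\begin{lemm}\label{decay}
If $|I|=2\lambda$, there is $t_1\in[t_0+\lambda,t_0+2\lambda]$ with $\cE(t_1)\le\Lambda^{-p/20}$.
\end{lemm}

\begin{proof}
Let $J$ be the set of $t\in[t_0+\lambda,t_0+2\lambda]$ with $\Theta(t)\le\Lambda^{-1/6}$. By \eqref{theta}, $|J|\ge\lambda/2$. For $t\in J$ and all $x$, interpolation and the Sobolev--Poincar\'e inequality give
\[
\Big|\int f\,dv-1\Big|\lesssim|f-\bar f|_{-1/2,2}\lesssim(\Theta X)^{1/2},
\]
so the left side is at most $1/4$. Since $|f|_{0,4}\lesssim\Lambda^\epsilon$, the function $f(t,x,\cdot)$ is $C\Lambda^{2\epsilon}$-admissible. Let $h=W_{-1}\p^\alpha f$, $|\alpha|=10$. Proposition \ref{coer} and \eqref{win} yield
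\begin{equation}\label{hs}
\frac1\lambda\int_J\sum_j\int|\xi|^{2s}|\hat h|^2\,d\xi\,dt\le\frac P{\nu\lambda}=P\Lambda^{2s-p}.
\end{equation}
For $j\ne0$ put
\[
\Gamma_j=\big(\Lambda^p|j|^{2s/(1+2s)}\big)^{1/(1+2s)}\ge\Lambda^{p/3}|j|^{2\delta},\qquad R_j=L_j/\Gamma_j .
\]
Then $R_j^{2s}=\Lambda^{2s-p}\Gamma_j$. Using Lemma \ref{avg} for $|\xi|\le R_j$ and \eqref{hs} for $|\xi|>R_j$, we get
\[
\frac1\lambda\int_J\sum_{j\ne0}\Gamma_j\int|\hat h|^2\,d\xi\,dt\le P .
\]
This and \eqref{hs} show that at some $t_1\in J$, for all $|\alpha|=10$,
\[
\sum_j\int\big(|j|^{2\delta}+|\xi/\lambda|^{2s}\big)|\hat h|^2\,d\xi\le P\Lambda^{-p/3}.
\]
Let $r=\Lambda^{-p/12}$. The frequencies with $j\ne0$ or $|\xi|\ge r\lambda$ contribute at most $Pr^{-2}\Lambda^{-p/3}=Pr^2$ to $\|h\|_{\delta,0}^2$. The others contribute at most $Cr^2X^2$, because $h=\p_i(W_{-1}\p^{\alpha-e_i}f)+O(\lambda^{-1}X)$ in $L^2$ for some $i$. Thus $\|\p^\alpha f\|_{\delta,-1}\le Pr$, and by \eqref{int}
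\[
\cE(t_1)\lesssim\sum_{|\alpha|=10}\|\p^\alpha f\|_{\delta,-1}\|\p^\alpha f\|_{-\delta,2k+1}\le P\Lambda^{-p/12}\le\Lambda^{-p/20}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
Start from $t_0=0$. As long as $t_i+2\lambda<T$, Lemma \ref{decay} gives $t_{i+1}\in[t_i+\lambda,t_i+2\lambda]$ with $\cE(t_{i+1})\le\Lambda^{-p/20}$. The intervals $[t_i,t_i+2\lambda]$, $i\ge1$, cover $[2\lambda,T)$. Apply \eqref{win} on each of them and on $[0,2\lambda]$, within $[0,T)$.
\end{proof}

\subsection{Macroscopic estimate}
We now prove Proposition \ref{macro}. For $t\le2\lambda$, \eqref{M} and $\nu\lambda\Lambda^\epsilon\le1$ give $M_q\lesssim K$. Also, \eqref{id} and \eqref{zero} give
\[
\|f(t)\|_{L^2}^2\le K^2+P\nu\lambda^{1+s}\le K^2+1 .
\]

Let $t\ge2\lambda$. By Proposition \ref{energy} and the Sobolev--Poincar\'e inequality,
\begin{equation}\label{osc}
\sup_x|f-\bar f|_{0,4}\lesssim\Lambda^{-p/40},\qquad\text{hence}\quad\sup_x\int|f-\bar f|\,W_2\,dv\le\tfrac14 .
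\end{equation}
The conservation of mass and energy then implies, for all $x$,
\begin{equation}\label{hyd}
\tfrac34\le\int f\,dv\le\tfrac54,\qquad\int fW_2\,dv\lesssim K .
\end{equation}

(a) \emph{Moments.} Fix $t^*\in[2\lambda,T)$. Let $\phi$ and $c$ be as in Proposition \ref{pov}, with $R=\frac c4\nu(t^*-t)$. By \eqref{hyd}, the bracket in that proposition is at most $-c/2$ except where $W_2\lesssim K$. Therefore
\[
(Q(f,f),\phi)\le-\frac c2\iint f\phi\,W_\gamma\,dxdv+K^{C_q}(1+R)^{-2}.
\]
On the other hand, $\p_t\phi=\frac c2\nu\phi/(W_2+R)\le\frac c2\nu\phi W_\gamma$, as $\gamma>-2$. So
\[
\frac d{dt}\iint f\phi\,dxdv\le\nu K^{C_q}(1+R)^{-2}.
\]
Since $\phi\le W_q$, with equality at $t=t^*$, integration gives $M_q(t^*)\le M_q(2\lambda)+CK^{C_q}$.

(b) \emph{Admissibility.} By the $H$-theorem and Jensen's inequality,
\[
\int\bar f\log\bar f\,dv\le\iint f_0\log f_0\,dxdv\le2\log K .
\]
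Distinguishing $\bar f\ge W_{-8}$ from $\bar f<W_{-8}$, and using Jensen's inequality again,
\[
\int\bar f\log_-\bar f\,dv\le C+8\int\bar f\log\la v\ra\,dv\lesssim\log K .
\]
Hence $\int\bar f\log_+\bar f\,dv\lesssim\log K$. For $|S|\le1/A$ it follows that
\[
\int_{S\cup\{|v|>A\}}\bar f\,dv\le A^{-1/2}+\frac{C\log K}{\log A}+\frac{CK}{A^2}.
\]
This is at most $1/4$ when $A$ is a large fixed power of $K$. By \eqref{osc} and \eqref{hyd}, $f(t,x,\cdot)$ is $K^C$-admissible for all $x$.

(c) \emph{The $L^2$ norm.} Let $s_0=\max\{-\gamma/2,0\}<s$. By \eqref{hyd}, and Hardy's inequality when $\gamma<0$, we have $\cN_f(f)\lesssim K|f|_{s_0,1}^2$. So \eqref{id}, (b) and Proposition \ref{coer} give
\[
\frac d{dt}\|f\|_{L^2}^2+\nu\|f\|_{L^2}^2+\nu K^{-C}\int|f|_{s,-1}^2\,dx\le\nu K^C\int|f|_{s_0,1}^2\,dx .
\]
For some fixed $\vartheta>0$ and $q_0\ge4$, interpolation and \eqref{hyd} yield
\[
|f|_{s_0,1}\lesssim|f|_{s,-1}^{1-\vartheta}|f|_{-2,q_0/2}^\vartheta,\qquad
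|f|_{-2,q_0/2}^2\lesssim\Big(\int fW_{q_0/2}\,dv\Big)^2\lesssim\int fW_{q_0}\,dv .
\]
By Young's inequality,
\[
\frac d{dt}\|f\|_{L^2}^2+\nu\|f\|_{L^2}^2\le\nu K^CM_{q_0}\le\nu K^CM_q .
\]
Together with (a), this proves Proposition \ref{macro}.\qed

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{th2}]
Fix $\epsilon<1/4$ as above. Choose $\vartheta\le\min\{\epsilon/10,\delta/14\}$ so small that $q=w/\vartheta\ge q_0$, and let $N_0\ge q+2$ be an integer. Put $K=\nu^{-\delta_0}$, which is at least $2$ for small $\nu$. Then $X(0)\lesssim K$.

Under \eqref{boot}, Propositions \ref{energy} and \ref{macro} and \eqref{rec} give
\[
X(t)\le K^{C_*}\lambda^{3\vartheta/2}\le K^{C_*}\Lambda^{\epsilon/3},\qquad0\le t<T,
\]
where $C_*\ge1$ does not depend on $\delta_0$, $\nu$ or $T$. Choose $\delta_0$ so that $K^{C_*}\le\Lambda^{\epsilon/3}$ and $\delta_0<p/120$. For small $\nu$, \eqref{boot} holds near $t=0$ and implies $X\le\frac12\Lambda^\epsilon$. By continuity it holds on $[0,T^*)$, and Theorem \ref{local} gives $T^*=\infty$. The two stated bounds follow from \eqref{boot} and \eqref{osc}.

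For \eqref{conv} we use \cite[Theorem 1.2 and Section 1.1.1]{IS}, which incorporates \cite{IMS,DV}. It says the following for $0\le\gamma+2s\le2$. Consider a global, periodic, smooth solution with rapidly decaying datum, whose mass density is bounded above and below and whose energy and entropy densities are bounded above. Then, away from the initial time, all its derivatives are bounded uniformly in time with all polynomial weights, and it converges to its Maxwellian faster than any power of $t$. The solution $\nu f$ satisfies these hypotheses on $[2\lambda,\infty)$, by \eqref{hyd}, \eqref{boot} and $f\log f\le f^2$. Interpolation gives \eqref{conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
We may assume that $m=\iint f_0\,dxdv>0$. The function $f$ solves \eqref{eq} with $\nu=1$ if and only if $f/m$ solves it with $\nu=m$ and datum $f_0/m$, which has mass one. Choose $N\ge N_0$ with $\vartheta=(N_0+4)/(N+4)\le\delta_0$. By \eqref{int} with $\lambda=1$, interpolating between $L^1\subset H^{-4}_0$ and $H^N_N$,
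\[
\|f_0/m\|_{H^{N_0}_{N_0}}\le C\big(\|f_0\|_{H^N_N}/m\big)^\vartheta\le C\varepsilon_0^\vartheta\,m^{-\vartheta}.
\]
Also $m\lesssim\|f_0\|_{H^N_N}\le\varepsilon_0$. For small $\varepsilon_0$ we thus have $m\le\nu_0$ and $\|f_0/m\|_{H^{N_0}_{N_0}}\le m^{-\delta_0}$. Theorem \ref{th2} gives the global solution, \eqref{conv}, and
\[
\sup_{t,x}|f|_{0,4}\le m^{1/2}\lesssim\|f_0\|_{H^N_N}^{1/2}.\qedhere
\]
\end{proof}

\end{document}
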